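\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\mean}[1]{\langle #1\rangle}

\begin{document}
\title{On helicity and topological conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1973 Arnold asked whether the helicity of an exact divergence-free vector field on a closed three-manifold is preserved by volume-preserving homeomorphisms that conjugate the flows. Edtmair and Seyfaddini answered this positively for flows without rest points. We give a positive answer for all fields with nondegenerate rest points, which form an open and dense set, and for a larger class that we call tame. More generally, we prove that the linking number of two invariant measures of a tame Lipschitz flow is a topological invariant. The proof compares the Gauss integrals of pairs of chords and shows that the error disappears after homogenization. In addition, we show that topologically conjugate Reeb flows in dimension three have the same contact volume.
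\end{abstract}
\tableofcontents

\section{Introduction and Main results}

Let $Y$ be a closed connected three-manifold, oriented by a volume form $m$. A vector field $X$ on $Y$ is \textbf{exact} if $\iota_Xm=d\alpha$ for some $1$-form $\alpha$. Its flow then preserves $m$, and its \textbf{helicity}
\[
\Hel(X):=\int_Y\alpha\wedge d\alpha
\]
does not depend on $\alpha$. Given a second field $X'$ on $Y'$, a \textbf{topological conjugacy} is a homeomorphism $h:Y\to Y'$ with $h\circ\varphi_t=\varphi'_t\circ h$ for all $t$, where $\varphi_t$ and $\varphi'_t$ are the two flows.

Arnold \cite{A} interpreted helicity as the average asymptotic linking number of two trajectories. He asked whether it is invariant under topological conjugacies that preserve volume and orientation; see also \cite{G}. The difficulty is that a long piece of a trajectory must be closed up by a short arc before its linking numbers make sense. The image of this arc under $h$ can wind around other trajectories without any bound.

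Gambaudo and Ghys \cite{GG} answered the question for suspensions of disk maps. Recently, Edtmair and Seyfaddini \cite{ES} answered it for all flows \emph{without rest points}. Their proof rests on $C^0$ symplectic geometry, in particular on the extension of the Calabi invariant obtained from link spectral invariants \cite{CHMSS}. A nondegenerate rest point survives small perturbations, so this leaves an open set of vector fields untreated on every three-manifold. The aim of this paper is to allow rest points.

Our strategy resembles the scheme by which Chen \cite{C} compares periodic Floer homology with the Floer homology of a link. There, an invariant of closed orbits is compared with an invariant of chords. The two differ by an error that stays bounded under iteration, so their homogenizations agree. Helicity is the homogenization of the Gauss integral of two chords, by which we mean two orbit segments. We therefore compare the two flows on chords, without closing them up, and then homogenize. No Floer theory is used. Our error term is not bounded, and we do not even know that it is integrable. The main work is to show that it disappears nevertheless.

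\begin{thm}\label{thm1}
Let $X$ and $X'$ be exact Lipschitz vector fields on $(Y,m)$ and $(Y',m')$. Suppose that their flows are conjugate by a homeomorphism that preserves volume and orientation. If $X$ is $C^1$ and all its zeros are nondegenerate, then
\[
\Hel(X)=\Hel(X').
\]
The same holds whenever $X$ is tame for $m$ in the sense of Definition \ref{def:tame}.
\end{thm}

By transversality, the fields with nondegenerate zeros are open and dense among exact $C^r$ fields, for each $1\le r\le\infty$. No condition is imposed on the zeros of $X'$, or on the modulus of continuity of $h$. We do not settle the question for rest sets that are not tame; see Section \ref{sec:remarks}.

\paragraph{Conventions.} Each manifold carries a fixed Riemannian metric. Measures are finite positive Borel measures. The letter $C$ denotes a constant that may change from line to line.

\paragraph{Structure of the paper.} Theorem \ref{thm1} follows from the results stated in Section \ref{sec:main}, after the preliminaries in Section \ref{sec:prelim}. Section \ref{sec:gauss} contains two lemmas on Gauss integrals and their means. In Section \ref{sec:comparison} we compare conjugate flows on chords. Section \ref{sec:vanishing} shows that the error has mean zero, and Section \ref{sec:proofs} proves the main results. Section \ref{sec:remarks} discusses what remains open.

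\subsection{Preliminaries}\label{sec:prelim}

Let $X$ be a Lipschitz vector field on a closed connected oriented three-manifold $Y$. Its flow is $\varphi_t$ and its zero set is $Z$. A periodic orbit always means a nonconstant one.

\subsubsection{Linking numbers of invariant measures}

\paragraph{Linking forms.} Let $\Delta\subset Y\times Y$ be the diagonal, let $\mathcal C:=(Y\times Y)\setminus\Delta$, and let $p_1,p_2$ be the projections to $Y$. By the K\"unneth formula, the Poincar\'e dual of $\Delta$ is represented by a $3$-form $\Omega$ that is a finite sum of products $p_1^*e\wedge p_2^*e'$ of closed forms. A \textbf{linking form} is a $2$-form $L$ on $\mathcal C$ that extends smoothly to the spherical blow-up of $Y\times Y$ along $\Delta$ and satisfies
\begin{equation}\label{eq:L}
dL=\Omega-[\Delta]
\end{equation}
as currents, for some such $\Omega$. Signs are chosen so that the integral of $L$ over a product of disjoint null-homologous closed curves is their linking number. One obtains $L$ by cutting off an angular form of the normal bundle of $\Delta$ and adding a smooth form on $Y\times Y$; see for instance \cite{CM}.

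The \textbf{Gauss density} of $X$ is the continuous function on $\mathcal C$ given by
\[
\Lambda(x,y):=L\big((X(x),0),(0,X(y))\big).
\]

\paragraph{Admissible measures.} An invariant measure $\mu$ is \textbf{null-homologous} if $\int e(X)\,d\mu=0$ for every closed $1$-form $e$. We call $\mu$ \textbf{admissible} if it is null-homologous and gives zero mass to each periodic orbit. The \textbf{linking number} of two admissible measures is
\[
\lk(\mu,\nu):=\int_{\mathcal C}\Lambda\,d(\mu\times\nu).
\]
The integral converges by Lemma \ref{lem:gauss}.

By (\ref{eq:L}), integrating $L$ against an exact $2$-form in either variable produces a primitive of that form. This gives two standard formulas. If $\iota_Xm=d\alpha$, then $m$ is admissible and
\begin{equation}\label{eq:hel}
\lk(m,m)=\Hel(X).
\end{equation}
If in addition $X$ and $\alpha$ are smooth, then for every admissible $\nu$,
\begin{equation}\label{eq:action}
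\lk(m,\nu)=\lk(\nu,m)=\int_Y\alpha(X)\,d\nu .
\end{equation}

\subsubsection{Leafwise forms}

The group $\mathbb R^2$ acts on $Y\times Y$ by $(t,t')\cdot(x,y)=(\varphi_tx,\varphi_{t'}y)$. The \textbf{leaf} of $(x,y)$ is the plane $\mathbb R^2$, mapped to $Y\times Y$ by this formula. A rectangle in a leaf is a pair of chords. We write $\partial_1,\partial_2$ for the derivatives in $t,t'$. A line on which $t$ is constant is called \textbf{vertical}.

A \textbf{leafwise $1$-form} is an expression $\sigma=\sigma_1dt+\sigma_2dt'$ with Borel coefficients on a subset of $Y\times Y$. We identify a function $g$ with the leafwise $2$-form $g\,dt\wedge dt'$. The equation $d\sigma=g$ means $\partial_1\sigma_2-\partial_2\sigma_1=g$ in the sense of distributions on each leaf. For example, $L$ restricts to $\Lambda$. Given invariant measures $\mu$ and $\nu$, the \textbf{mean} of $g$ is
\[
\mean g:=\int g\,d(\mu\times\nu).
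\]

A continuous map is \textbf{leafwise $C^1$} if its derivatives along the flow, or along the $\mathbb R^2$-action, exist and are continuous. For a homotopy we ask the same of the derivative in the homotopy parameter. A topological conjugacy is leafwise $C^1$, because $t\mapsto h(\varphi_tx)$ has derivative $X'(h(\varphi_tx))$.

\subsubsection{Tame flows}

The following is a relative form of Conley's notion of an isolated invariant set \cite{Co}.

\begin{definition}\label{def:tame}
A compact invariant set $K\subset Y$ is \textbf{isolating} if $Z\cap K$ has a compact neighborhood $N$ in $Y$ such that every orbit contained in $K\cap N$ is a rest point. We say that $X$ is \textbf{tame} for a measure $\mu$ if there are isolating sets $K_1\subset K_2\subset\cdots$ that cover $Y\setminus Z$ up to a set of $\mu$-measure zero.
\end{definition}

The field $X$ is tame for every measure in each of the following cases.
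\begin{enumerate}[label=\textbf{T.\arabic*}]
\item\label{T1} $Z$ is empty, or more generally an isolated invariant set. Take $K_n=Y$.
\item\label{T2} $X$ is $C^1$ and divergence-free, and its zeros are nondegenerate. At a zero, $DX$ is invertible and has trace zero. A pair of imaginary eigenvalues would force the third eigenvalue to vanish, so the zero is hyperbolic. By the Hartman--Grobman theorem, \ref{T1} holds.
\item $Z$ has a basis of invariant open neighborhoods. Take the $K_n$ to be their complements, and $N=\emptyset$. Here $Z$ may be highly degenerate, and may have interior.
\end{enumerate}

\subsection{Main results}\label{sec:main}

Our main theorem concerns arbitrary admissible measures. They may be singular, and the flows need not preserve any volume form.

\begin{thm}\label{thm2}
Let $X$ and $X'$ be Lipschitz vector fields on closed connected oriented three-manifolds $Y$ and $Y'$, each equipped with a linking form. Let $h:Y\to Y'$ be a topological conjugacy, and let $\mu,\nu$ be admissible measures for $X$. Then the following hold.
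\begin{enumerate}
\item (Naturality) The measures $h_*\mu$ and $h_*\nu$ are admissible for $X'$.
\item (Invariance) If $X$ is tame for $\mu+\nu$, then
\[
\lk(h_*\mu,h_*\nu)=\deg(h)\,\lk(\mu,\nu).
\]
\end{enumerate}
\end{thm}

For Reeb flows, this freedom in the measures lets us drop the assumption that $h$ preserves volume. For a contact form $\lambda$, we orient $Y$ by $\lambda\wedge d\lambda$ and write $\Vol(Y,\lambda):=\int_Y\lambda\wedge d\lambda$.

\begin{thm}\label{thm3}
Let $(Y,\lambda)$ and $(Y',\lambda')$ be closed connected contact three-manifolds. Any topological conjugacy of their Reeb flows preserves orientation, and if one exists then
\[
\Vol(Y,\lambda)=\Vol(Y',\lambda').
\]
In particular, two closed Riemannian surfaces with topologically conjugate geodesic flows have the same area.
\end{thm}

\paragraph{Related results.}
The closest earlier result is that of Edtmair and Seyfaddini \cite{ES}, which contains the case of Theorem \ref{thm1} where the fields are smooth and have no zeros. They also extend helicity to topological flows without rest points, answering a second question of Arnold. We do not recover that extension. M\"uller and Spaeth \cite{MS} earlier proved invariance for certain contact vector fields and suspensions.

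The fact that an integrable coboundary of a measurable function has mean zero is the key to \cite{GG}, and our truncation argument is a two-dimensional form of it. Linking numbers of invariant measures are studied in \cite{CI,KV}, where integrability statements of the type of Lemma \ref{lem:gauss} appear. Croke and Kleiner \cite{CK} proved that a $C^1$ conjugacy of geodesic flows preserves volume. Theorem \ref{thm3} removes the differentiability assumption for surfaces, with no condition on curvature.

\paragraph{Outline of the proof.}
An isotopy from the identity to $h$ shows that the two Gauss densities differ by $d\sigma$, plus a term of mean zero. Here $\sigma$ is a leafwise $1$-form that is continuous on $\mathcal C$. If $\sigma$ were bounded, homogenization would give $\mean{d\sigma}=0$ at once. However, we have no control on $\sigma$ near $\Delta$.

Away from the rest points, a neighborhood of $\Delta$ meets each leaf in thin bands, along which the two orbits travel together. On such a band, $\sigma$ can be reduced to a bounded form plus $W\theta$. The form $\theta$ is closed and bounded, and the function $W$ measures how much $h$ twists one orbit around the other. Although $W$ may be huge, its derivative along the band is bounded. Truncating the values of $W$ therefore makes the form bounded, and changes its differential by a bounded term that tends to zero.

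When both orbits pass near a rest point, the band widens into a large cell. The isolation hypothesis ensures that at most one band with large $W$ enters the cell, and at most one leaves it. The cell thus contributes a difference of two values of $W$, and truncation can only decrease such a difference. Stokes' theorem bounds the untruncated difference by an integrable quantity, so dominated convergence applies.

\section{Gauss integrals and homogenization}\label{sec:gauss}

\begin{lemma}\label{lem:gauss}
There is a constant $C$ such that, whenever $x$ and $y$ lie on different orbits,
\begin{equation}\label{eq:vertical}
\int_0^1|\Lambda(x,\varphi_ty)|\,dt\le C .
\end{equation}
Consequently, $\Lambda$ is integrable for any two invariant measures that give zero mass to each periodic orbit.
\end{lemma}

\begin{proof}
The function $\Lambda$ is bounded away from $\Delta$, and it vanishes if $x$ or $y$ is in $Z$. After subdividing $[0,1]$, it suffices to treat a nonconstant orbit segment $y(t)$ that lies with $x$ in one chart of a fixed finite atlas.

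Write $y=x+rn$ with $|n|=1$. The coefficients of $L$ are bounded in the coordinates $(x,r,n)$. Since $X$ is Lipschitz, the vector $(X(x),X(y))$ has bounded components in these coordinates. As $\Lambda=L\big((X(x),X(y)),(0,X(y))\big)$, we obtain
\[
|\Lambda(x,y(t))|\le C(1+|\dot n(t)|).
\]
Let $v=\dot y/|\dot y|$. Then $|\dot v|\le C$ almost everywhere, again because $X$ is Lipschitz. Let $\vartheta\in[0,\pi]$ be the angle between $n$ and $v$. The point $n$ moves on the sphere directly towards $v$, so $\dot\vartheta\le-|\dot n|+|\dot v|$ almost everywhere. Hence $\int|\dot n|\,dt\le\pi+C$, which proves (\ref{eq:vertical}).

Under the hypothesis on the measures, each nonconstant orbit is a null set. Thus (\ref{eq:vertical}) holds for almost every pair in $(Y\setminus Z)^2$. By invariance, $\mean{|\Lambda|}$ is the mean of the left side of (\ref{eq:vertical}).
\end{proof}

The next lemma says that bounded errors disappear after homogenization.

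\begin{lemma}\label{lem:bounded}
Let $\sigma$ be a bounded leafwise $1$-form on an invariant set of full $\mu\times\nu$-measure. If $d\sigma=g$ with $g$ integrable, then $\mean g=0$.
\end{lemma}

\begin{proof}
Fix $\beta\in C_c^\infty(\mathbb R^2)$ with integral $1$, and let $\beta_n(t,t')=n^{-2}\beta(t/n,t'/n)$. On each leaf,
\[
\Big|\int\beta_n\,g\Big|=\Big|\int d\beta_n\wedge\sigma\Big|\le C/n.
\]
By invariance, the mean of $\int\beta_ng$ over the base point of the leaf is $\mean g$. Let $n\to\infty$.
\end{proof}

\section{Comparison on chords}\label{sec:comparison}

In this section $Y'=Y$, and the conjugacy $h$ is isotopic to the identity through homeomorphisms $h_s$. Put $H=h\times h$. Let $\Lambda$ and $\Lambda'$ be the Gauss densities of $X$ and $X'$ for linking forms $L$ and $L'$, with associated $3$-forms $\Omega$ and $\Omega'$. Leaves always refer to $X$.

We use the following approximation. Let $f_s$ be a continuous homotopy between leafwise $C^1$ maps $f_0,f_1$ into a manifold. Then $f_s$ can be approximated, within any positive continuous tolerance, by a leafwise $C^1$ homotopy with the same ends. Indeed, embed the target in Euclidean space and take a smooth approximation $\tilde f_s$. Add $(1-s)(f_0-\tilde f_0)+s(f_1-\tilde f_1)$, and project back to the target.

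Applying this to $h_s$ gives a leafwise $C^1$ homotopy $k_s:Y\to Y$ from the identity to $h$, uniformly close to $h_s$. The maps $k_s$ need not be injective.

\begin{lemma}\label{lem:natural}
If $\mu$ is null-homologous, then $\int(k_s^*e)(X)\,d\mu=0$ for each closed $1$-form $e$ and each $s$. In particular, $h_*\mu$ is null-homologous.
\end{lemma}

\begin{proof}
The function $(k_s^*e)(X)-e(X)$ is the derivative along the flow of the continuous function $\int_0^se(\partial_rk_r)\,dr$. Its $\mu$-integral therefore vanishes. For $s=1$ we have $(k_1^*e)(X)=e(X')\circ h$.
\end{proof}

\begin{prop}\label{prop:comparison}
There are a continuous leafwise $1$-form $\sigma$ on $\mathcal C$ and a continuous function $\kappa$ on $Y\times Y$ such that
\begin{equation}\label{eq:comparison}
\Lambda'\circ H-\Lambda=d\sigma+\kappa\quad\text{on }\mathcal C,
\end{equation}
and $\mean\kappa=0$ for all null-homologous measures $\mu$ and $\nu$.
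\end{prop}

\begin{proof}
We have $\Lambda'\circ H=H^*L'$ on leaves. We treat $H^*L'-L'$ and $L'-L$ separately.

\emph{Step 1.} The maps $h_s\times h_s$ preserve $\mathcal C$. Approximate them by a leafwise $C^1$ homotopy $F_s:\mathcal C\to\mathcal C$ from the identity to $H$. Let $P_s=k_s\times k_s$. For a homotopy $F$, write $I_F=\int_0^1\iota_{\partial_s}F^*(\cdot)\,ds$. Since $dL'=\Omega'$ on $\mathcal C$, Stokes' theorem gives
\[
H^*L'-L'=d(I_FL')+I_F\Omega' .
\]
The homotopies $F$ and $P$ are uniformly close and have the same ends. Geodesic interpolation in $Y\times Y$ joins them relative to the ends. As $\Omega'$ is closed on all of $Y\times Y$, it follows that $I_F\Omega'-I_P\Omega'$ is the differential of a continuous leafwise $1$-form on $\mathcal C$.

The function $I_P\Omega'$ is continuous on $Y\times Y$, and we claim that it has mean zero. Only the terms $p_1^*e\wedge p_2^*e'$ of degrees $(2,1)$ and $(1,2)$ contribute to it. A term of degree $(2,1)$ contributes, up to sign,
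\[
\int_0^1 (k^*e)(\partial_s,X)(s,x)\cdot(k_s^*e')(X)(y)\,ds .
\]
Its integral in $y$ vanishes by Lemma \ref{lem:natural}. The other degree is symmetric.

\emph{Step 2.} Call a smooth $2$-form on $Y\times Y$ \emph{split} if it is a finite sum of products $p_1^*e\wedge p_2^*e'$, each having a closed factor. Only terms of degree $(1,1)$ survive on leaves, so a split form has mean zero.

Write each closed form in $\Omega$ and $\Omega'$ as a harmonic form plus an exact form. The purely harmonic terms agree, by the K\"unneth formula. Hence $\Omega'-\Omega=d\beta$ with $\beta$ split. By (\ref{eq:L}), $L'-L-\beta$ is a closed current on $Y\times Y$, so it is cohomologous to a closed split form $\beta'$. On $\mathcal C$, the smooth form $L'-L-\beta-\beta'$ is exact as a current, and so has a smooth primitive.

Adding the two steps proves the proposition, with $\kappa=I_P\Omega'+\beta+\beta'$.
\end{proof}

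\section{Vanishing of the error term}\label{sec:vanishing}

This section involves only the field $X$. Its purpose is to remove the boundedness assumption from Lemma \ref{lem:bounded}.

\begin{prop}\label{prop:vanishing}
Let $K$ be an isolating set. Let $\mu,\nu$ be invariant measures carried by $K\setminus Z$ that give zero mass to each periodic orbit. Let $\sigma$ be a continuous leafwise $1$-form on $\mathcal C$. Suppose that $g:=d\sigma$ is continuous on $\mathcal C$ and satisfies the bound (\ref{eq:vertical}) in place of $\Lambda$. Then $\mean g=0$.
\end{prop}

Let $\mathcal O$ be the set of pairs $(x,y)$ in $K\setminus Z$ such that $x$ and $y$ are recurrent in both time directions and lie on different orbits. It is invariant, is contained in $\mathcal C$, and has full measure. We work on $\mathcal O$ throughout. In a given leaf, we write $x(t)$ and $y(t')$ for the two orbits. Constants may depend on $\sigma$, but not on the leaf.

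\subsection{Excursions and the choice of constants}

Let $N$ be as in Definition \ref{def:tame}. Choose a smooth function $\psi_0:Y\to[0,1]$ that is supported in $\operatorname{int}N$ and equals $1$ on an open set $U\supset Z\cap K$. Choose an open set $V\supset Z\cap K$ with $\overline V\subset U$. By compactness, there is $T\ge1$ such that
\begin{equation}\label{eq:T}
x\in K\ \text{ and }\ \varphi_{[-T,T]}(x)\subset N\quad\Longrightarrow\quad x\in V .
\end{equation}
Define compact sets
\[
A_\pm:=\{x\in K\setminus V:\ \varphi_{\pm t}(x)\in N\text{ for }0\le t\le2T+1\}.
\]
They are disjoint by (\ref{eq:T}), and contain no rest point. They also contain no periodic point of period at most $2T+1$, since its orbit would lie in $K\cap N$.

An \textbf{excursion} of an orbit is a component of $\{t:x(t)\in\operatorname{int}N\}$. For a nonconstant recurrent orbit in $K$, all excursions are bounded; otherwise the whole orbit would lie in $K\cap N$. An excursion is \textbf{long} if its length exceeds $3T+10$. Let $\psi=\psi_0$ on long excursions and $\psi=0$ elsewhere, and put
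\[
\Psi(x,y):=\psi(x)\psi(y).
\]
This is a Borel function that is $C^1$ on each leaf, with uniformly bounded derivatives.

A \textbf{cell} is a product $c=I\times I'$ of two long excursions in a leaf. The cells in a leaf are disjoint and have area $|c|\ge1$. On each leaf $\Psi=\sum_c\Psi_c$, where $\Psi_c$ has compact support in $c$.

Points close to $Z\cap K$ lie on long excursions. Hence there is an open set $V_0\supset Z\cap K$ on which $\psi=1$. Choose an open set $V_1\supset Z\cap K$ with $\overline{V_1}\subset V_0$. The compact set
\[
Q_0:=(K\setminus V_1)\cup\varphi_{[-T-2,T+2]}(K\setminus V)
\]
is disjoint from $Z$. Let $\zeta$ be a smooth function on $Y$ that equals $1$ near $Q_0$ and whose support $Q$ is disjoint from $Z$.

Choose a smooth $1$-form $\eta$ with $\eta(X)\ge2$ on $Q$. Near $\Delta$, set $u(x,y):=\eta_x(\exp_x^{-1}y)$. By continuity, there are $p\in(0,1)$ and $\delta_0>0$ such that
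\begin{equation}\label{eq:mono}
(\partial_2u)(x,\varphi_{t'}y)\ge1\quad\text{if }x\in Q,\ \dist(x,y)<\delta_0\text{ and }|t'|\le p .
\end{equation}
Next, choose $\delta_1\in(0,\delta_0)$ with the following properties.
\begin{enumerate}[label=\textbf{D.\arabic*}]
\item\label{D1} $\delta_1$ is less than $\dist(V,Y\setminus U)$, $\dist(V_1,Y\setminus V_0)$ and $\dist(A_+,A_-)$.
\item\label{D2} $\dist(z,\varphi_sz)>\delta_1$ whenever $z\in A_+\cup A_-$ and $p\le|s|\le2T+1$.
\end{enumerate}
Finally, choose $a\in(0,p/2)$ with $2a\max|X|<\delta_1/4$. Then choose $\delta\in(0,\delta_1/4)$ so that $|u|<a/2$ whenever $\dist(x,y)\le\delta$.

By \ref{D1} and the definition of $Q_0$, for pairs in $\mathcal O$ we have
\begin{equation}\label{eq:deep}
x\notin Q_0\ \text{ and }\ \dist(x,y)<\delta_1\quad\Longrightarrow\quad\Psi(x,y)=1 .
\end{equation}

\subsection{A normal form near the diagonal}

Let $\chi$ be a smooth function that equals $1$ near $\Delta$ and is supported in $\{\dist<\delta\}$. The form $(1-\chi)\sigma$ and its differential are bounded. By Lemma \ref{lem:bounded}, replacing $\sigma$ by $\chi\sigma$ does not change $\mean g$. It also preserves the bound (\ref{eq:vertical}). So we assume from now on that $\sigma$ is supported in $\{\dist<\delta\}$.

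Suppose that $x\in Q$ and $\dist(x,y)\le\delta$. By (\ref{eq:mono}), the pair $(x,y)$ lies on a vertical interval on which $u$ increases from $-a$ to $a$. We call this interval a \textbf{passage}. Its length is at most $2a<1$, and $\dist<\delta_1/2$ on it. Two passages are equal or disjoint. On a passage, $\sigma$ vanishes where $|u|\ge a/2$.

Fix a smooth function $B:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,-a/2]$ and $1$ on $[a/2,\infty)$. On a passage $(t_-,t_+)$, define
\begin{align*}
W&:=\int_{t_-}^{t_+}\sigma_2\,dt', & \theta&:=d\big(B(u)\big),\\
G&:=\int_{t_-}^{t'}\sigma_2-W B(u), & f&:=B(u)\,\partial_1W-\int_{t_-}^{t'}g .
\end{align*}
The form $\theta$ is closed and bounded, and has integral $1$ on each passage. Set $W$, $G$ and $f$ equal to zero outside the passages.

\begin{lemma}\label{lem:normal}
Over $\{x\in\operatorname{int}Q\}$, the function $G$ is $C^1$ on leaves, and
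\[
\sigma=W\theta+f\,dt+dG,\qquad |f|\le C .
\]
Along the passages, $\partial_2W=0$ and $|\partial_1W|\le C$.
\end{lemma}

\begin{proof}
The interval $\{|u|<a\}$ of a passage persists and varies continuously when $t$ varies. If it ceases to meet $\{\dist\le\delta\}$, then $\sigma$ vanishes on it, and the formulas agree with the extension by zero. Since $\sigma$ vanishes near the ends of the interval, $d\sigma=g$ gives
\[
\partial_1\int_{t_-}^{t'}\sigma_2=\sigma_1+\int_{t_-}^{t'}g,\qquad\text{and so}\qquad \partial_1W=\int_{t_-}^{t_+}g .
\]
The identity for $\sigma$ follows by differentiating $G$. The bounds follow from (\ref{eq:vertical}) for $g$. Finally, $G$, $f$ and $W\theta$ vanish on the part of a passage where $|u|\ge a/2$, so they extend by zero with the stated regularity.
\end{proof}

Put $\tilde\sigma:=\sigma-d(\zeta(x)G)$. This form is continuous on leaves, is supported in $\{\dist\le\delta_1/2\}$, and satisfies $d\tilde\sigma=g$. Where $x$ is near $Q_0$, it equals $W\theta+f\,dt$.

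For $1\le M<\infty$, let $\tau_M(w):=M\tanh(w/M)$, and let $\tau_\infty(w):=w$. Each $\tau_M$ is $1$-Lipschitz and vanishes at $0$. As $M\to\infty$, we have $\tau_M(w)\to w$ and $\tau_M'(w)\to1$.

\subsection{The contribution of a cell}

For a cell $c$ and $1\le M\le\infty$, define
\[
J_M(c):=\int_c\tau_M(W)\,d\Psi\wedge\theta .
\]
The following estimate is where the isolation of the rest points is used.

\begin{lemma}\label{lem:cell}
There is a constant $C$, independent of $c$ and $M$, such that $|J_M(c)|\le|J_\infty(c)|+C$.
\end{lemma}

\begin{proof}
Let $c=I\times I'$. Let $I_+$ consist of the first $T$ units of time in $I$, and $I_-$ of the last $T$ units. Define $I'_\pm$ in the same way. By (\ref{eq:T}), $x(t)\in V$ for $t\in I\setminus(I_+\cup I_-)$. If $t\in I_\pm$ and $x(t)\notin V$, then $x(t)\in A_\pm$. The same holds for $y$.

Let $E$ be the set of points of the leaf that lie on a passage and at which $d\Psi_c\ne0$. Suppose that a point of $c$ lies on a passage and that $x(t)$ or $y(t')$ is in $V$. Then both are in $U$ by \ref{D1}, so $d\Psi_c=0$ there. Hence $x(t),y(t')\notin V$ on $E$. Since $\dist(A_+,A_-)>\delta_1$, we obtain
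\[
E=E_+\cup E_-,\qquad E_\pm\subset I_\pm\times I'_\pm .
\]
Write $J_M=J_M^++J_M^-$ accordingly. We claim that there are numbers $w_\pm$, independent of $M$, such that
\begin{equation}\label{eq:claim}
|J_M^+-\tau_M(w_+)|\le C,\qquad |J_M^-+\tau_M(w_-)|\le C .
\end{equation}
This proves the lemma, because
\[
|J_M|\le|\tau_M(w_+)-\tau_M(w_-)|+2C\le|w_+-w_-|+2C\le|J_\infty|+4C .
\]

We prove the first inequality of (\ref{eq:claim}); the second follows by reversing time. Choose $r>0$ so that $\dist(x,y)<r$ implies $\dist(\varphi_sx,\varphi_sy)<\delta$ for $|s|\le T+2$. Let $M_0$ be the supremum of $|\sigma_2|$ on the compact set $\{\dist\ge r\}$.

If $|W|\le M_0$ on $E_+$, take $w_+=0$. The inequality holds because $E_+$ has area at most $T^2$.

Otherwise, some passage through $E_+$ contains a point $(t_0,t_0')$ with $\dist(x(t_0),y(t_0'))<r$. Here $t_0\in I_+$, $x(t_0)\notin V$, and $t_0'$ is within distance $1$ of $I'_+$. For $|s|\le T+2$, we have $x(t_0+s)\in Q_0$, and $(t_0+s,t_0'+s)$ lies on a passage. These passages form a band $\mathcal B$. Let $w_+:=W(t_0,t_0')$. We make three observations.

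\begin{itemize}
\item \emph{We have $\mathcal B\cap E=E_+$.} The band misses $E_-$ because $I$ is long. Now let $(t,t'')\in E_+$, and put $t_1':=t_0'+t-t_0$. Then $(t,t_1')\in\mathcal B$ and $|t''-t_1'|\le2T+1$. Moreover, $y(t'')\in A_+$, and
\[
\dist(y(t''),y(t_1'))<\delta_1/2+\delta<\delta_1 .
\]
By \ref{D2}, $|t''-t_1'|<p$. By (\ref{eq:mono}), the two points lie on the same passage. So $(t,t'')\in\mathcal B$.

\item \emph{We have $|W-w_+|\le C$ on $\mathcal B$.} This follows from the bound on $\partial_1W$ in Lemma \ref{lem:normal}.

\item \emph{We have $\int_{\mathcal B}d\Psi_c\wedge\theta=1$.} On the passage with $s=-T-2$, we have $t\notin I$, so $\Psi_c=0$. On the passage with $s=T+2$, we have $t\in I\setminus(I_+\cup I_-)$ and $t'\in I'$, because both excursions are long. There $x(t)\in V$ and $y(t')\in U$, so $\Psi_c=1$. The form $\theta$ is closed and vanishes near the other two sides of $\mathcal B$. Stokes' theorem gives the assertion.
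\end{itemize}

Since $\mathcal B$ has bounded area and $\tau_M$ is $1$-Lipschitz, these observations give $|J_M^+-\tau_M(w_+)|\le C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:vanishing}}

Where $x$ is near $Q_0$, define
\[
\sigma_M:=\tau_M(W)\theta+f\,dt,\qquad g_M:=d\sigma_M=g-(1-\tau_M'(W))\,dW\wedge\theta .
\]
Thus $\sigma_\infty=\tilde\sigma$. These forms are supported in $\{\dist\le\delta_1/2\}$. By (\ref{eq:deep}), their products with $1-\Psi$ or $d\Psi$ vanish where $x\notin Q_0$. We extend these products by zero to all of $\mathcal O$.

For $M<\infty$, the form $(1-\Psi)\sigma_M$ is bounded and its differential is integrable. Lemma \ref{lem:bounded} gives
\begin{equation}\label{eq:M}
\mean{(1-\Psi)g_M}=\mean{d\Psi\wedge\sigma_M}.
\end{equation}
By Lemma \ref{lem:normal}, $|g_M|\le|g|+C$, and $g_M\to g$ pointwise. So the left side of (\ref{eq:M}) tends to $\mean{(1-\Psi)g}$ as $M\to\infty$.

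For the right side, we average over cells. Given an integrable function $q$ that vanishes outside the cells, let $\overline q$ equal $|c|^{-1}\int_cq$ on each cell $c$, and zero elsewhere. Since $\mu$ and $\nu$ are invariant, their conditional measures on excursions are uniform. Hence $\mean{\overline q}=\mean q$.

The form $\Psi_c\tilde\sigma$ is continuous and has compact support in $c$. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int_cd\Psi\wedge\tilde\sigma=-\int_c\Psi g .
\end{equation}
Since $f$ is bounded, for every $M\le\infty$ the integral $\int_cd\Psi\wedge\sigma_M$ differs from $J_M(c)$ by at most $C|c|$. Lemma \ref{lem:cell} and (\ref{eq:stokes}) therefore give
\[
\Big|\int_cd\Psi\wedge\sigma_M\Big|\le\int_c|g|+C|c| .
\]
So the functions $\overline{d\Psi\wedge\sigma_M}$ are dominated by a fixed integrable function. On each individual cell $W$ is bounded, so by (\ref{eq:stokes}) they converge pointwise to $-\overline{\Psi g}$. Hence the right side of (\ref{eq:M}) tends to $-\mean{\Psi g}$.

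We conclude that $\mean{(1-\Psi)g}=-\mean{\Psi g}$, that is, $\mean g=0$. \qed

\section{Proof of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
Reversing the orientation of $Y'$ changes the sign of its linking numbers, so we may assume that $\deg h=1$. A homeomorphism between closed smooth three-manifolds is a uniform limit of diffeomorphisms \cite{Mo,Mu}. The homeomorphism group of a closed manifold is locally contractible \cite{EK}. Thus $h$ is isotopic to a diffeomorphism. We use this diffeomorphism to transport $X'$ and its linking form to $Y$, which puts us in the setting of Section \ref{sec:comparison}.

The first statement follows from Lemma \ref{lem:natural}, since $h$ maps periodic orbits to periodic orbits.

For the second, restrict $\mu$ and $\nu$ to $Y\setminus Z$. This changes neither their admissibility nor the two linking numbers. Let $\sigma$ and $\kappa$ be given by Proposition \ref{prop:comparison}, and put
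\[
g:=d\sigma=\Lambda'\circ H-\Lambda-\kappa .
\]
Since $\Lambda'(hx,h\varphi_ty)=\Lambda'(hx,\varphi'_thy)$, Lemma \ref{lem:gauss} for $X$ and $X'$ shows that $g$ satisfies (\ref{eq:vertical}). In particular, $g$ is integrable.

Let $K_n$ be the isolating sets of Definition \ref{def:tame} for $\mu+\nu$. Proposition \ref{prop:vanishing} makes no homological assumption, so it applies to the restrictions of $\mu$ and $\nu$ to $K_n$. It gives $\int_{K_n\times K_n}g\,d(\mu\times\nu)=0$. Letting $n\to\infty$, we obtain $\mean g=0$. Since also $\mean\kappa=0$,
\[
\lk(h_*\mu,h_*\nu)-\lk(\mu,\nu)=\mean{\Lambda'\circ H-\Lambda}=0 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \ref{T2}, the first statement is a special case of the second. Apply Theorem \ref{thm2} with $\mu=\nu=m$, and use $h_*m=m'$ and (\ref{eq:hel}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
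Let $R,R'$ be the Reeb vector fields, and let $m=\lambda\wedge d\lambda$ and $m'=\lambda'\wedge d\lambda'$. Then $\iota_Rm=d\lambda$ and $\iota_{R'}m'=d\lambda'$, so $m$ and $m'$ are admissible. By the first statement of Theorem \ref{thm2}, so are $h_*m$ and $\nu:=h^{-1}_*m'$. Since $\lambda(R)=1$ and $\lambda'(R')=1$, formula (\ref{eq:action}) gives
\[
\lk(m,\nu)=\nu(Y)=\Vol(Y',\lambda'),\qquad \lk(h_*m,m')=(h_*m)(Y')=\Vol(Y,\lambda).
\]
Reeb flows have no rest points, so Theorem \ref{thm2} yields
\[
\Vol(Y,\lambda)=\deg(h)\Vol(Y',\lambda').
\]
Both volumes are positive. Hence $\deg h=1$ and the volumes agree.

Finally, the geodesic flow of a closed surface is a Reeb flow on its unit tangent bundle, with contact volume $2\pi$ times the area.
\end{proof}

\section{Rest points that are not tame}\label{sec:remarks}

This section is informal, and nothing above depends on it.

Our proof does not cover every degenerate rest set. Suppose that a rest point has homoclinic loops of all small sizes. Two orbits may then follow each other through many such loops within one excursion. Several bands with large values of $W$ could enter the same cell, and truncation does not decrease a signed sum of three or more numbers. The proof of Lemma \ref{lem:cell} then breaks down, and we do not know whether Theorem \ref{thm1} remains true.

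One possible remedy is to replace the truncation $\tau_M$ by the spectral invariants of \cite{CHMSS,C}. On the sphere, their homogenizations are quasimorphisms, so the error in a composition is bounded regardless of how much the maps twist. Using this near a rest point would require a version of these invariants for return maps that are only piecewise defined. Arnold's second question, on extending helicity to topological flows, is also not addressed here in the presence of rest points.

\end{document}
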